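\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\var}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\jy}{\langle y\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Generic blowup for the mass-critical NLS]{Generic blowup and the threshold manifold for the mass-critical NLS in large dimensions}
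\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing mass-critical equation $i\pa_tu+\Delta u+|u|^{\frac4d}u=0$ in $\R^d$, $d\geq7$, with mass at most slightly above that of the ground state. We prove that an open and dense set of data in the energy space leads either to scattering or to nearly self-similar blowup. Under the spectral property of Merle and Rapha\"el the latter is log-log blowup, which is therefore the only stable blowup regime, in $H^1$ and in every $H^s$ with $0<s<1$. The main step concerns an arbitrary $H^2$ blowup solution outside the stable regime. Near such a solution, the data with pseudo-conformal blowup form a $C^1$ hypersurface, with stable blowup on one side and no blowup at nearby times on the other. This proves a conjecture of Perelman in these dimensions, without symmetry or flatness assumptions.
\end{abstract}

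\maketitle

\section{Introduction}

This paper is devoted to the Cauchy problem
\begin{equation}\label{nls}
\begin{cases} i\pa_tu+\Delta u+|u|^{\frac4d}u=0,\quad (t,x)\in\R\times\R^d,\\ u(0,x)=u_0(x),\end{cases}
\end{equation}
for a complex valued function $u$. The following operations map solutions to solutions:

$\bullet$ {\bf Translations and phase rotations:} $u\mapsto e^{i\gamma}u(t+t_0,x+x_0)$;

$\bullet$ {\bf Galilean boosts:} $u\mapsto e^{i\nu\cdot x-i|\nu|^2t}u(t,x-2\nu t)$;

$\bullet$ {\bf Scaling:} $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$;

$\bullet$ {\bf Pseudo-conformal transformations:}
\begin{equation}\label{pc}
u\mapsto(1+at)^{-\frac d2}e^{\frac{ia|x|^2}{4(1+at)}}\,u\Big(\frac t{1+at},\frac x{1+at}\Big).
\end{equation}
All of them preserve the $L^2$ norm. The mass and the energy
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac d{2(d+2)}\int|u|^{2+\frac4d}$$
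are conserved. An $H^1$ solution is either global for $t\geq0$, or blows up at a finite time $T$ with $\|\nabla u(t)\|_{L^2}\to\infty$. We say that it \emph{scatters} if it is global and belongs to $L^{2(d+2)/d}([0,\infty)\times\R^d)$. The data which scatter form an open subset of $L^2$.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+4/d}=0$, see \cite{Kw}. If $M(u_0)<M(Q)$, the solution is global and scatters \cite{We83,Do}. If $M(u_0)=M(Q)$, the only $H^1$ blowup solution, up to the symmetries, is
$$S(t,x)=|t|^{-\frac d2}Q\Big(\frac x{|t|}\Big)e^{\frac{i|x|^2}{4t}-\frac it},\qquad t<0,$$
by \cite{Me}. It blows up at the pseudo-conformal rate $\|\nabla S(t)\|_{L^2}\sim|t|^{-1}$.

For masses slightly above $M(Q)$, Perelman \cite{Pe} constructed a stable blowup regime in dimension one, and Merle and Rapha\"el developed a general theory. It rests on the following property, where $\Lambda=\frac d2+y\cdot\nabla$ and $V=Q^{4/d}$.

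{\bf Spectral property.} Let $\mathcal L_1=-\Delta+\frac{d+4}{2d}\,y\cdot\nabla V$ and $\mathcal L_2=-\Delta+\frac12\,y\cdot\nabla V$. There is $c>0$ such that
$$H(\var):=(\mathcal L_1\var_1,\var_1)+(\mathcal L_2\var_2,\var_2)\geq c\int\big(|\nabla\var|^2+e^{-|y|}|\var|^2\big)$$
for all $\var=\var_1+i\var_2\in H^1$ with $\var_1\perp Q,\Lambda Q,yQ$ and $\var_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$.

It is proved in \cite{MR1} for $d=1$. Numerically assisted proofs are given in \cite{FMR} for $d=2,3,4$, and in \cite{YRZ} for $5\leq d\leq10$ and for radial functions when $d=11,12$. Set
$$\mathcal B=\{u_0\in H^1(\R^d):M(u_0)<M(Q)+\alpha^*\}.$$

\begin{theorem}[\cite{MR1,MR2,MR3,MR4,Ra}]\label{thm:MR}
Assume the spectral property and let $\alpha^*$ be small. If $u_0\in\mathcal B$ and $u$ blows up at $T<\infty$, then either
\begin{equation}\label{loglog}
\lim_{t\to T}\frac{\|\nabla u(t)\|_{L^2}}{\|\nabla Q\|_{L^2}}\Big(\frac{T-t}{\log|\log(T-t)|}\Big)^{\frac12}=\frac1{\sqrt{2\pi}},
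\end{equation}
or $\|\nabla u(t)\|_{L^2}\geq c(u_0)/(T-t)$ for $t$ near $T$. The data satisfying \eqref{loglog} form an open subset of $\mathcal B$.
\end{theorem}

The log-log regime also survives rough perturbations. If $u_0\in\mathcal B$ satisfies \eqref{loglog} and $0<s<1$, then all data close to $u_0$ in $H^s$ blow up with a scale obeying the log-log law. This is due to Colliander and Rapha\"el \cite{CR} for $d=2$. For $d\geq3$, under the spectral property, it is due to Sun and Zheng \cite{SZ} when $s>1/(1+\min\{1,4/d\})$, and to Ma, Miao, Song and Zheng \cite{MMSZ} for all $s>0$.

These results leave open whether the log-log regime is the \emph{only} stable one, because the second alternative of Theorem \ref{thm:MR} might also hold on an open set. Bourgain and Wang \cite{BW} constructed solutions $u\approx S+z$ of this second kind for $d=1,2$, with $z$ smooth and very flat at the blowup point. Perelman conjectured that pseudo-conformal blowup is a codimension one phenomenon, see \cite{KS,MRS}. For $d=1$, Krieger and Schlag \cite{KS} found a codimension one set of such solutions near $S$, in the measurable category and in a strong topology. Merle, Rapha\"el and Szeftel \cite{MRS} proved that radial Bourgain--Wang solutions in dimension two are unstable. Both papers study solutions which are constructed for the purpose. To prove that a regime is generic, one has to treat every solution outside it.

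We do this for $d\geq7$. Fix $0<\vartheta<\frac12$. Let $\mathcal S$ be the set of data in $\mathcal B$ which scatter. Let $\mathcal L$ be the set of data in $\mathcal B$ which blow up at a finite time $T$ with
\begin{equation}\label{stable}
\sup_{t<T}\,(T-t)^{\frac12+\vartheta}\|\nabla u(t)\|_{L^2}<\infty .
\end{equation}
When the spectral property holds, Theorem \ref{thm:MR} shows that $\mathcal L$ is exactly the set of log-log data. In what follows $\alpha^*=\alpha^*(d,\vartheta)>0$ is small.

\begin{theorem}[Generic dichotomy]\label{thm:generic}
Let $d\geq7$. The sets $\mathcal S$ and $\mathcal L$ are open in $H^1$, and $\mathcal S\cup\mathcal L$ is dense in $\mathcal B$. In particular, the data which blow up outside the regime \eqref{stable} form a nowhere dense set.
\end{theorem}

\begin{theorem}[Threshold manifold]\label{thm:manifold}
Let $d\geq7$. Let $u_0\in H^2\cap(\mathcal B\setminus\mathcal L)$ and assume that $u$ blows up at $T<\infty$. There are $\tau>0$, a neighborhood $\mathcal U$ of $u_0$ in $H^2$, and a $C^1$ hypersurface $\M\ni u_0$ which divides $\mathcal U$ into two open sets $\mathcal U_\pm$, with the following properties.

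$(i)$ If $v_0\in\mathcal U_+$, then $v_0\in\mathcal L$ and $v$ blows up before time $T+\tau$.

$(ii)$ If $v_0\in\M$, then $v$ blows up before time $T+\tau$, in the pseudo-conformal regime \eqref{BWform} below.

$(iii)$ If $v_0\in\mathcal U_-$, then $v$ exists on $[0,T+\tau]$.
\end{theorem}

\begin{corollary}[Rough data]\label{cor:rough}
Let $d\geq7$, assume the spectral property, and let $0<s\leq1$. The data which scatter or blow up in the log-log regime contain an open and dense subset of $\{u_0\in H^s:M(u_0)<M(Q)+\alpha^*\}$.
\end{corollary}

\begin{remark}
For $d\geq13$, Theorems \ref{thm:generic} and \ref{thm:manifold} use no spectral assumption and no numerical result. For $7\leq d\leq12$ they use the radial spectral property established in \cite{YRZ}. In all cases we use the theorem of Kim \cite{Kim} on embedded eigenvalues.
\end{remark}

\begin{remark}
The dimensions $d\leq6$ are not covered. The proof needs the embedding $\dot W^{2,\frac{2d}{d-2}}\subset L^{\frac{2d}{d-6}}$, which says that $H^2$ radiation is very small on the support of a concentrated bubble. Without the spectral property we prove \eqref{stable} but not \eqref{loglog}. We make no claim about the solutions in $(iii)$ after time $T+\tau$. For the critical gKdV equation, a threshold manifold was obtained in \cite{MMNR}.
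\end{remark}

\subsection{Outline of the proof}

The first step is a description of the blowup solutions outside $\mathcal L$.

\begin{proposition}[The two regimes]\label{prop:two}
Let $d\geq7$. The set $\mathcal L$ is open. If $u_0\in\mathcal B\setminus\mathcal L$ and $u$ blows up at $T<\infty$, then $\|\nabla u(t)\|_{L^2}\geq c(u_0)/(T-t)$ for $t$ near $T$. If moreover $u_0\in H^2$, there are $u^*\in H^1$ and an image $S_*$ of $S$ under the symmetries such that
\begin{equation}\label{BWform}
\|u(t)-S_*(t)-u^*\|_{L^2}=O(T-t),\qquad\lim_{t\to T}(T-t)\|\nabla u(t)\|_{L^2}\in(0,\infty).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:generic} and Corollary \ref{cor:rough}, given Proposition \ref{prop:two} and Theorem \ref{thm:manifold}]
It remains to prove density, so let $u_0\in\mathcal B\cap C_c^\infty$. If $u$ blows up, then $u_0\in\mathcal L$, or $u_0$ is a limit of elements of $\mathcal L$ by Theorem \ref{thm:manifold}. If $u$ is global and $a>0$, the solution \eqref{pc} scatters, because its $L^{2(d+2)/d}_{t,x}$ norm on $[0,\infty)$ equals that of $u$ on $[0,1/a)$. Its datum $e^{ia|x|^2/4}u_0$ tends to $u_0$ in $H^1$ as $a\to0$. This proves the theorem.

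The set $\mathcal S\cup\mathcal L$ is then dense for the $H^s$ topology as well. By \cite{SZ,MMSZ}, each of its points has an $H^s$ neighborhood of scattering data or of log-log data. This proves the corollary.
\end{proof}

We write a concentrated solution as a bubble of scale $\lambda$ plus radiation. As in \cite{Pe,MRS}, the bubble carries a parameter $m$, its excess of mass. To leading order $m$ is constant and $\lambda_{tt}=-m/\lambda^3$. Thus $m>0$ gives nearly self-similar collapse, $m=0$ gives the pseudo-conformal rate, and $m<0$ gives a bounce. We must show that the final value of $m$ depends on the data in a nondegenerate way.

The difficulty is that a change of $m$ by $\epsilon$ shifts the phase of the bubble by $\epsilon\lambda^{-3}$. This shift acts back on $m$ through the radiation, about which we assume nothing. Let $n$ be the size of the radiation on the bubble, and let $ds=dt/\lambda^2$. The feedback is of size $\int\lambda^{-3}n^2\,ds$. We prove that $\int\lambda^{-4}n^2\,ds$ is bounded, uniformly near every $H^2$ blowup solution outside $\mathcal L$. This leaves one power of $\lambda$ to spare.

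Section 2 contains the linear theory. Proposition \ref{prop:two} is proved in Section 3, and Theorem \ref{thm:manifold} in Section 4.

\section{Notation and linear estimates}

\subsection{Some notation}
From now on $d\geq7$. We set $p=1+\frac4d$, $f(u)=|u|^{p-1}u$ and $(u,v)=\Re\int u\bar v$. We write $\|\cdot\|_r$ for the $L^r(\R^d)$ norm, $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$, and
$$S^0=L^\infty_tL^2_x\cap L^2_tL^{2^*}_x,\qquad N^0=L^2_tL^{2_*}_x.$$
The Strichartz estimate \cite{KT} states that $\|\zeta\|_{S^0}\lesssim\|\zeta(t_0)\|_2+\|(i\pa_t+\Delta)\zeta\|_{N^0}$. The number $\delta>0$ is small, depending on $d$ and $\vartheta$, and $\alpha^*$ is small depending on $\delta$. Until Section \ref{ss:end}, implicit constants depend only on $d$ unless stated otherwise.

Let $L_+=-\Delta+1-pV$ and $L_-=-\Delta+1-V$. The linearization at $Q$ is the real linear operator
$$\A\var=i\big(\Delta-1+f'(Q)\big)\var=L_-\var_2-iL_+\var_1 .$$
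We use the following facts \cite{We85,Kw,CGNT}. One has $L_-\geq0$, $\ker L_-=\R Q$, $L_+\geq0$ on $Q^\perp$, and $\ker L_+=\operatorname{span}\nabla Q$. Also
$$L_+\Lambda Q=-2Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad L_-(yQ)=-2\nabla Q,\quad\int VQ^2=\tfrac{d+2}2\int Q^2 .$$
Let $\rho$ be the radial solution of $L_+\rho=\frac14|y|^2Q$. Then $(Q,\rho)=\frac18\|yQ\|_2^2>0$. We have $|\nabla^jQ|\lesssim Q\lesssim e^{-|y|}$ and $|\nabla^j\rho|\lesssim\jy^CQ$ for $j\leq2$. The space
$$\mathcal K=\operatorname{span}_\R\{iQ,\ \Lambda Q,\ i|y|^2Q,\ \rho,\ \nabla Q,\ iyQ\}$$
is invariant under $\A$ and contains $\ker\A$, and $\A$ is nilpotent on it. The form $(i\cdot,\cdot)$ is nondegenerate on $\mathcal K$. Let $\Pi$ be the projection onto $\mathcal K$ with kernel $\{\var:(i\var,e)=0\ \forall e\in\mathcal K\}$. It commutes with $\A$.

\subsection{Nonlinear estimates and local theory}
Since $1<p<2$, for $w\in\C\setminus\{0\}$ and $h\in\C$ we have
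\begin{equation}\label{taylor}
\begin{aligned}
|f(w+h)-f(w)-f'(w)h|&\lesssim\min\big(|h|^p,|w|^{p-2}|h|^2\big),\\
|f'(w+h)-f'(w)|&\lesssim\min\big(|h|^{p-1},|w|^{p-2}|h|\big),\\
|f'(w+h)-f'(w)-f''(w)h|&\lesssim|w|^{p-2}|h|\min\big(1,|h|/|w|\big).
\end{aligned}
\end{equation}
In particular $f:S^0\to N^0$ is $C^1$. On a compact interval of existence, the map $u_0\mapsto u$ is therefore $C^1$ from $L^2$ to $S^0$, and the linearized flow is invertible on $L^2$.

On such an interval, the solution depends continuously on the data in $H^1$. Moreover $H^2$ regularity persists, with locally uniform bounds and with $u_t\in S^0$; see \cite{Ka,Ca}. It follows that $u\in L^2_tW^{2,2^*}_x$. Indeed $\Delta u+|u|^{4/d}u=-iu_t$, and the potential is the sum of a bounded function and a function which is small in $L^{d/2}$.

\subsection{The spectrum of the linearized operator}

\begin{proposition}\label{prop:spec}
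The complexification of $\A$ has no nonzero eigenvalue in $L^2$.
\end{proposition}

We need two bounds on $V$. Write $\mathbb Eh=\int hQ^2/\int Q^2$, so that $\mathbb EV=\frac{d+2}2$.

\begin{lemma}\label{lem:V}
There is $\mu>0$ such that $V\leq d(d+1)U$, where $U=\mu^2(1+\mu^2|y|^2)^{-2}$. Moreover,
$$X:=\mathbb EV\cdot\mathbb EV^{-1}-1\leq\frac{4d+2}{(d+1)(d-4)}.$$
\end{lemma}

\begin{proof}
Let $k=-Q'/(rQ)>0$. Then $rk'=r^2k^2-dk+V-1$ and $V'=-\frac4drkV$. Differentiating, we find
\begin{align*}
\big(r^{d+1}Q^2k'\big)'&=2r^{d+1}Q^2k\big(k-\tfrac2dV\big),\\
\big(r^{d+1}Q^2(k'+\tfrac2drk^2)\big)'&=\tfrac4dr^{d+1}Q^2k(k-1).
\end{align*}
Since $k(0)=(V(0)-1)/d$, we have $k'<0$ for small $r$. At a first zero of $k'$ we would have $k\geq\frac2dV$. As $V$ decreases, $k-\frac2dV$ and $k'$ would then be positive for all larger $r$, contradicting $k\to0$. So $k$ is strictly decreasing.

The function differentiated in the second identity vanishes at $0$ and at infinity. Its derivative changes sign at most once, from positive to negative. Hence $k(0)>1$ and $k'+\frac2drk^2>0$.

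Consider $w=V^{-1/2}$ as a function of $\sigma=r^2$. Then $w_\sigma=kw/d$ is increasing, so $w$ is convex. With $\mu^2=k(0)/d$ this gives $w\geq w(0)(1+\mu^2\sigma)$. The first claim follows, because $V(0)/\mu^2=d^2+d/k(0)$.

For the second claim we use a comparison of moments in the manner of Borell \cite{Bo}. Let $J_\beta=\int_0^\infty w^{-\beta}\sigma^{d/2-1}d\sigma$, so that $1+X=J_{d+2}J_{d-2}/J_d^2$. Choose $A,B>0$ such that the moments $\tilde J_\beta$ of $\tilde w=A+B\sigma$ satisfy $\tilde J_d=J_d$ and $\tilde J_{d+2}=J_{d+2}$. Let $\sigma(t)$ and $\tilde\sigma(t)$ be the lengths of $\{w\leq t\}$ and $\{\tilde w\leq t\}$, and set $F=\sigma^{d/2}-\tilde\sigma^{d/2}$. Then
$$J_\beta-\tilde J_\beta=\frac{2\beta}d\int_0^\infty t^{-\beta-1}F(t)\,dt.$$
The function $\sigma$ is concave where it is positive and grows logarithmically, while $\tilde\sigma$ is convex. So $\{F>0\}$ is a bounded interval $(t_1,t_2)$. Integrating $t^{-d-3}(t^2-t_1^2)(t^2-t_2^2)F\leq0$ gives $J_{d-2}\leq\tilde J_{d-2}$. Finally, the beta integral gives
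$$\frac{\tilde J_{d+2}\tilde J_{d-2}}{\tilde J_d^2}=\frac{(d+2)(d-1)}{(d+1)(d-4)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spec}]
Since $L_+\geq0$ and $L_->0$ on $Q^\perp$, all eigenvalues are purely imaginary. A nonzero one yields $\omega>0$ and real functions $\psi_1,\psi_2\in H^2\setminus\{0\}$ with
\begin{equation}\label{eig}
L_+\psi_1=\omega\psi_2,\qquad L_-\psi_2=\omega\psi_1 .
\end{equation}
The identities of Section 2.1 give $\psi_1\perp Q,|y|^2Q,yQ$ and $\psi_2\perp\Lambda Q,\nabla Q$. Kim \cite{Kim} proved that \eqref{eig} has no such solution with $\omega>1$, for ground states in all dimensions $d\geq3$ and for all $1<p<\frac{d+2}{d-2}$. So assume $\omega\leq1$. By rotation invariance we may assume that $\psi_1,\psi_2$ are radial, or that their spherical means vanish.

\textbf{Step 1}: The nonradial case. By stereographic projection, the eigenvalues of $-\Delta\Psi=cU\Psi$ in $\dot H^1$ are $c=(2j+d)(2j+d-2)$, $j\geq0$. The eigenfunctions correspond to the spherical harmonics of degree $j$ on $\mathbb S^d$. By Lemma \ref{lem:V}, $L_--1\geq0$ on a subspace of codimension one. Hence $L_-\geq1$ on $Q^\perp$. In the same way,
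\begin{equation}\label{coer}
\mathfrak b(\Psi):=\big((L_+-1)\Psi,\Psi\big)\geq\frac{d+4}{d(d+1)}\int V\Psi^2
\end{equation}
under $d+2$ linear conditions on $\Psi$. Two conditions suffice for radial $\Psi$, and $d$ suffice if the spherical means of $\Psi$ vanish.

Let $e\in\operatorname{span}(\Lambda Q,\nabla Q)$. Then $L_+e\in\R Q$ and $(L_-^{-1}e,\psi_1)=0$. So $\phi=c\psi_1+e$ satisfies
$$(L_+\phi,\phi)=c^2\omega^2(L_-^{-1}\psi_1,\psi_1)\leq(L_-^{-1}\phi,\phi)\leq\|\phi\|_2^2,$$
that is, $\mathfrak b(\phi)\leq0$. In the nonradial case $\operatorname{span}(\psi_1,\nabla Q)$ has dimension $d+1$. This contradicts \eqref{coer}.

\textbf{Step 2}: The radial case, $d\geq13$. Choose $\Psi=\phi+tQ\neq0$ with $\phi\in\operatorname{span}(\psi_1,\Lambda Q)$ such that \eqref{coer} holds. Since $\phi\perp Q$ and $(L_+-1)Q=-Q-\frac4dVQ$,
$$\mathfrak b(\Psi)=\mathfrak b(\phi)-\Big(3+\frac4d\Big)\|Q\|_2^2\,t^2-\frac8d\,t\,\big((V-\mathbb EV)Q,\Psi\big).$$
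We maximize in $t$, and use the Cauchy--Schwarz inequality together with $\mathbb E\big[(V-\mathbb EV)^2/V\big]=\frac{d+2}2X$. This gives
$$\mathfrak b(\Psi)\leq\frac{8(d+2)}{d(3d+4)}\,X\int V\Psi^2 .$$
By Lemma \ref{lem:V}, this contradicts \eqref{coer} as soon as $16(d+2)(2d+1)<(3d+4)(d^2-16)$. That is $3d^3-28d^2-128d-96>0$, which holds for $d\geq13$.

\textbf{Step 3}: The radial case, $7\leq d\leq12$. Here the radial spectral property holds \cite[Theorem 1.1]{YRZ}, and we use a virial argument as in \cite{MS}. We have $2\mathcal L_1=[L_+,\Lambda]$ and $2\mathcal L_2=[L_-,\Lambda]$. Hence \eqref{eig} gives $H(\psi_1+i\psi_2)=0$; this is justified by replacing $\Lambda$ with difference quotients of dilations. Set
$$\var_1=\psi_1-c_1\Lambda Q,\quad\var_2=\psi_2-c_2Q,\qquad c_1=\frac{(\psi_1,\Lambda Q)}{\|\Lambda Q\|_2^2},\quad c_2=-\frac{(\psi_2,\Lambda^2Q)}{\|\Lambda Q\|_2^2}.$$
Then $\var$ satisfies the orthogonality conditions of the spectral property. Using $2\mathcal L_1\Lambda Q=L_+\Lambda^2Q+2\Lambda Q$ and $2\mathcal L_2Q=L_-\Lambda Q$, we compute
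$$(\mathcal L_1\var_1,\var_1)-(\mathcal L_1\psi_1,\psi_1)=\omega c_1c_2\|\Lambda Q\|_2^2=(\mathcal L_2\psi_2,\psi_2)-(\mathcal L_2\var_2,\var_2).$$
So $H(\var)=0$, and $\var=0$. Then $\omega\psi_1=c_2L_-Q=0$, a contradiction.
\end{proof}

\subsection{Strichartz estimates near a moving bubble}
Given parameters $\lambda>0$, $\gamma,b\in\R$ and $x_0,\xi\in\R^d$, define the unitary operator
$$\G h(x)=\lambda^{-\frac d2}e^{i\gamma+i\xi\cdot y-i\frac b4|y|^2}h(y),\qquad y=\frac{x-x_0}\lambda,$$
and let $W=\G Q$. When the parameters depend on $t$, we use the rescaled time $ds=dt/\lambda^2$. Put
$$\varpi=e^{-|y|/(2d)},\qquad[\zeta]=\|\varpi\,\G^{-1}\zeta\|_2,\qquad r_j=\tfrac{2d}{d-2-2j}\quad(j=0,1,2).$$
Scaling and the H\"older and Sobolev inequalities give
\begin{equation}\label{scal}
\|\lambda^{-2}\G h\|_{N^0}=\|h\|_{L^2_sL^{2_*}_y},\qquad\big\|\lambda^{-j}[\zeta]\big\|_{L^2_s}\lesssim\|\zeta\|_{L^2_tL^{r_j}_x}\lesssim\|\nabla^j\zeta\|_{L^2_tL^{2^*}_x}.
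\end{equation}
The next lemma inverts a Volterra operator in time, in the spirit of \cite{Be}.

\begin{lemma}\label{lem:lin}
Assume that $|b|+|\xi|+|\lambda_s/\lambda|+|(x_0)_s/\lambda|+|\gamma_s-1|\lesssim\delta$ on $[t_0,t_1]$. Let $\zeta\in S^0$ solve $i\zeta_t+\Delta\zeta+f'(W)\zeta=F\in N^0$. Let $\zeta^{\rm in}$ solve $i\zeta^{\rm in}_t+\Delta\zeta^{\rm in}=F$ with $\zeta^{\rm in}(t_0)=\zeta(t_0)$. Then, for $j=0,1,2$,
\begin{align}
\big\|\lambda^{-j}[\zeta]\big\|_{L^2_s}&\lesssim\big\|\lambda^{-j}[\zeta^{\rm in}]\big\|_{L^2_s}+\|\lambda^{-j}\Pi\G^{-1}\zeta\|_{L^2_sL^2_y},\label{loc}\\
\|\zeta\|_{S^0}&\lesssim\|\zeta(t_0)\|_2+\|F\|_{N^0}+\|\Pi\G^{-1}\zeta\|_{L^2_sL^2_y}.\label{str}
\end{align}
\end{lemma}

\begin{proof}
Write $if'(Q)-\Pi=\varpi B\varpi$, where $B$ is bounded on $L^2$. For $\tau>0$ let $K(\tau)=\varpi e^{i\tau(\Delta-1)}\varpi B$. These operators are compact, they are continuous in $\tau$, and $\|K(\tau)\|\lesssim\langle\tau\rangle^{-d/2}$.

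\textbf{Step 1}: Constant parameters. After complexification, the Laplace transform $\hat K(\mu)$ is compact, is continuous on $\{\Re\mu\geq0\}$, and tends to $0$ at infinity. We claim that $1-\hat K(\mu)$ is injective.

Let $g=\hat K(\mu)g$. Then $g=\varpi\psi$, where $\psi\in L^2+L^\infty$ is the free outgoing resolvent applied to $\varpi Bg$, and $(\mu-\A+\Pi)\psi=0$. Applying $\Pi$ gives $(\mu+1-\A)\Pi\psi=0$. Hence $\Pi\psi=0$ and $\A\psi=\mu\psi$.

We next check that $\psi\in L^2$. This is clear unless $\mu=i\omega$ with $|\omega|\geq1$, say $\omega\geq1$. In that case $\psi_\pm=\psi_1\pm i\psi_2$ solve
$$(-\Delta+1\pm\omega)\psi_\pm=\tfrac{p+1}2V\psi_\pm+\tfrac{p-1}2V\psi_\mp=:F_\pm ,$$
so $\psi_+\in H^2$. If $\omega=1$, then $\psi_-\in L^2$ because $d\geq5$. If $\omega>1$, the identity $\Im\int F_+\bar\psi_+=0$ implies $\Im\int F_-\bar\psi_-=0$. The smooth function $\hat F_-$ then vanishes on the sphere of radius $\sqrt{\omega-1}$, and again $\psi_-\in L^2$.

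Proposition \ref{prop:spec} now gives $\psi\in\ker\A$, so $\psi=\Pi\psi=0$. This proves the claim. Thus $(1-\hat K)^{-1}$ is bounded and analytic in the right half plane. By the Paley--Wiener theorem, $1-K*$ has a bounded causal inverse on $L^2_sL^2_y$.

\textbf{Step 2}: Slowly varying parameters. Let $g=\varpi\G^{-1}\zeta$ and $g^{\rm in}=\varpi\G^{-1}\zeta^{\rm in}$. Primes denote values at time $s'$. Duhamel's formula reads
$$g(s)=g^{\rm in}(s)+\int_{s_0}^sR(s,s')\big(Bg+\varpi^{-1}\Pi\G^{-1}\zeta\big)(s')\,ds',\qquad R=\varpi\G^{-1}e^{i(t-t')\Delta}\G'\varpi .$$
We have $\|R\|\lesssim\min\{1,(\lambda\lambda'/(t-t'))^{d/2}\}$. We compare the kernel $(\lambda'/\lambda)^jR(s,s')$ with $\varpi e^{i(s-s')(\Delta-1)}\varpi$. Let $L$ be large and $\delta\leq1/L$.

The region $s-s'\leq1/L$ contributes $O(1/L)$ to both operator norms. In the region $s-s'\geq L$ we have $\theta:=t-t'\gtrsim L\max(\lambda,\lambda')^2$. Transferred to $L^2(dt)$, the first kernel is bounded there by
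$$\frac C\theta\Big(\frac{\lambda^2}\theta\Big)^{\frac{d-2-2j}4}\Big(\frac{\lambda'^2}\theta\Big)^{\frac{d-2+2j}4}.$$
Both exponents are at least $\frac14$. By Schur's test this region contributes $O(L^{-1/4})$, and the same bound holds for the second kernel. In the region $1/L\leq s-s'\leq L$, the difference of the two kernels tends to $0$ in Hilbert--Schmidt norm as $\delta\to0$, uniformly. This follows from the explicit kernel of $e^{it\Delta}$.

Taking $L$ large and then $\delta$ small, we deduce \eqref{loc} from Step 1. Since $\|f'(W)\zeta\|_{N^0}\lesssim\|[\zeta]\|_{L^2_s}$, the case $j=0$ and the Strichartz estimate give \eqref{str}.
\end{proof}

\section{Proof of Proposition \ref{prop:two}}

\subsection{Control of the geometrical parameters}
We call $u\in\mathcal B$ \emph{concentrated} if $|E(u)|<\alpha^*\|\nabla u\|_2^2$. By the variational characterization of $Q$, see \cite{We83,MR1}, such a function is close to $Q$ in $H^1$ after rescaling, translation and phase rotation. The implicit function theorem then gives a locally unique decomposition
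$$u=\G(Q+m\rho)+z,\qquad z=\G\var,\qquad\Pi\var=0,$$
with $\lambda\sim\|\nabla u\|_2^{-1}$ and
$$\|z\|_2+\lambda\|\nabla z\|_2+|b|+|\xi|+|m|\leq\delta .$$
The parameters are smooth functions of $u$, also for the $L^2$ and $H^{-1}$ topologies.

Let $u(t)$ be a solution which is concentrated on an interval starting at $t_0$. Set $n=[z]$, $\beta=b/\lambda$ and $\nu=\xi/\lambda$. Define $a=(a_0,\dots,a_5)$ by
\begin{equation}\label{ode}
\begin{gathered}
m_t=\frac{a_0}{\lambda^2},\qquad\lambda_t=-\beta+\frac{a_1}\lambda,\qquad(x_0)_t=2\nu+\frac{a_2}\lambda,\\
\gamma_t=|\nu|^2+\frac{1+a_3+\xi\cdot a_2}{\lambda^2},\qquad\nu_t=\frac{a_4-\frac b2a_2}{\lambda^3},\qquad\beta_t=\frac{m+a_5+ba_1}{\lambda^3}.
\end{gathered}
\end{equation}
Let $\mathcal X_a=-ia_1\Lambda-ia_2\cdot\nabla-a_3-a_4\cdot y+\frac{a_5}4|y|^2$. A direct computation shows that $w=\G^{-1}u$ solves
$$iw_s+\Delta w-w+\tfrac m4|y|^2w+f(w)+\mathcal X_aw=0.$$
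Put $h=m\rho+\var$ and
$$\mathcal N=f(Q+h)-f(Q)-f'(Q)h,\qquad\mathcal R=ia_0\rho+\mathcal X_a(Q+m\rho)+\tfrac{m^2}4|y|^2\rho .$$
Then the radiation solves
\begin{equation}\label{zeq}
iz_t+\Delta z+f'(W)z+\HH=0,\qquad\HH=\lambda^{-2}\G(\mathcal N+\mathcal R).
\end{equation}
Pairing the equation for $w$ with $e\in\mathcal K$ and using $\Pi\var=0$, we get
\begin{equation}\label{asys}
\big(ia_0\rho+\mathcal X_a(Q+h),e\big)=-\big(\mathcal N+\tfrac m4|y|^2h,e\big).
\end{equation}
At $h=0$ the left side defines an invertible linear map of $a$. By \eqref{taylor}, $|\mathcal Ne|\lesssim\jy^CV|h|^2$. Hence
\begin{equation}\label{abound}
|a|\lesssim n^2+m^2 .
\end{equation}
In particular Lemma \ref{lem:lin} applies. We will also use the quantities
$$q=m/\lambda^2,\qquad\E=\beta^2-q.$$
By \eqref{ode} they satisfy
\begin{equation}\label{ode2}
q_s=2bq+O(\lambda^{-2}|a|),\qquad\E_s=O(\lambda^{-2}|a|),\qquad b_s=m-b^2+O(|a|).
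\end{equation}
We write $q_\pm$ for the positive and negative parts of $q$.

\begin{lemma}\label{lem:energy}
One has $q_-\lesssim|E(u)|+\lambda^{-2}n^2$.
\end{lemma}

\begin{proof}
Let $\varphi=\xi\cdot y-\frac b4|y|^2$. We expand $\lambda^2E(u)=E(e^{i\varphi}(Q+h))$ in $h$. The term of order zero is $\frac12\int|\nabla\varphi|^2Q^2\sim b^2+|\xi|^2$. Since $\Pi\var=0$, the linear term is
$$\big(-Q-2i\xi\cdot\nabla Q+ib\Lambda Q+|\nabla\varphi|^2Q,\,h\big)=-m(Q,\rho)+O\big(\delta(b^2+|\xi|^2)\big).$$
The remainder is at least $\frac12\|\nabla(e^{i\varphi}h)\|_2^2-C\int(V|h|^2+|h|^{p+1})$. By the Gagliardo--Nirenberg inequality this is at least $-C(n^2+m^2)$. So $\lambda^2E(u)\geq-m(Q,\rho)-C(n^2+m^2)$, and the lemma follows.
\end{proof}

\subsection{Regularity of the radiation}
Consider a curve of solutions through $u$ which is $C^1$ with values in $S^0$. Let $\pa$ be the derivative along this curve at fixed $t$. Set $\zeta=\pa z$ and
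$$\chi=|\pa\gamma|+\lambda^{-1}(|\pa\lambda|+|\pa x_0|)+|\pa b|+|\pa\xi|.$$

\begin{lemma}\label{lem:der}
Let $Y=\|\chi m^2\|_{L^2_s}+\|(n+|m|)\pa m\|_{L^2_s}$. Then
\begin{align}
|\pa a|&\lesssim(n+|m|)([\zeta]+|\pa m|)+\chi(n^2+m^2),\label{da}\\
\|\zeta\|_{S^0}&\lesssim\|\zeta(t_0)\|_2+\|\chi n\|_{L^2_s}+Y,\label{dz}\\
\|\pa\HH\|_{N^0}&\lesssim\delta^{2/d}\big(\|\zeta(t_0)\|_2+\|\chi n\|_{L^2_s}\big)+Y.\label{dH}
\end{align}
\end{lemma}

\begin{proof}
We differentiate in the original variables, so that no derivative falls on $\var$. Since $\lambda^{-2}\G\mathcal N=f(u)-f(W)-f'(W)(u-W)$,
$$\pa(\lambda^{-2}\G\mathcal N)=\big(f'(u)-f'(W)\big)\pa(u-W)+\big(f'(u)-f'(W)-f''(W)(u-W)\big)\pa W.$$
Here $\pa(u-W)=\zeta+\pa(m\G\rho)$ and $|\pa W|\lesssim\chi\jy^2|W|$. By \eqref{taylor}, the right side equals $(f'(u)-f'(W))\zeta+\lambda^{-2}\G J$, where
$$|J|\lesssim\jy^CV|h|\Big(|\pa m|+\chi|m|+\chi\min(1,|h|/Q)\Big).$$
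We also have $|f'(Q+h)-f'(Q)|\lesssim Q^{p-2}|h|$. So the derivative of $(\mathcal N,e)$ is bounded by the right side of \eqref{da}. The other terms of \eqref{asys} are linear in $h$. Differentiating \eqref{asys} therefore gives \eqref{da}.

Next, $\|f'(u)-f'(W)\|_{d/2}\lesssim\delta^{4/d}$. Moreover
$$\jy^CV|\var|\min(1,|\var|/Q)\lesssim|\varpi\var|^{1+2/d},$$
and the right side has $L^{2_*}$ norm $n^{1+2/d}$. Using \eqref{abound} and \eqref{da} for the term $\mathcal R$, we obtain
$$\|\pa\HH\|_{N^0}\lesssim\delta^{4/d}\|\zeta\|_{S^0}+\delta^{2/d}\|\chi n\|_{L^2_s}+Y.$$
Finally, $\zeta$ solves $i\zeta_t+\Delta\zeta+f'(W)\zeta=-\pa\HH-f''(W)(\pa W,z)$, and the last term is $O(\|\chi n\|_{L^2_s})$ in $N^0$. Differentiating $(iz,\G e)=0$ gives $\|\Pi\G^{-1}\zeta\|_2\lesssim\chi n$. Now \eqref{str} yields \eqref{dz}, and \eqref{dH} follows.
\end{proof}

We apply this to translations in space and, as in \cite{Ka}, to translations in time.

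\begin{lemma}\label{lem:reg}
On any compact interval $[t_0,t_1]$ on which $u$ is concentrated,
\begin{equation}\label{H1}
\|\nabla z\|_{S^0}+\|\lambda^{-1}n\|_{L^2_s}\lesssim\|\nabla z(t_0)\|_2+\|\lambda^{-1}m^2\|_{L^2_s}.
\end{equation}
If $u(t_0)\in H^2$, then
\begin{equation}\label{H2}
\|z_t\|_{S^0}+\|\lambda^{-2}n\|_{L^2_s}\lesssim C_0+\|\lambda^{-2}m^2\|_{L^2_s},
\end{equation}
where $C_0$ depends only on a bound for $\|u(t_0)\|_{H^2}$.
\end{lemma}

\begin{proof}
Let $A_j=\|\lambda^{-j}n\|_{L^2_s}$ and $B_j=\|\lambda^{-j}m^2\|_{L^2_s}$. Let $z^{\rm in}$ solve $iz^{\rm in}_t+\Delta z^{\rm in}+\HH=0$ with $z^{\rm in}(t_0)=z(t_0)$. By \eqref{loc}, \eqref{scal} and $\Pi\var=0$,
$$A_j\lesssim\|\nabla^jz^{\rm in}\|_{L^2_tL^{2^*}_x}.$$
For space translations, $\chi\lesssim\lambda^{-1}$ and $\pa m=0$. So \eqref{dH} and the Strichartz estimate give $A_1\lesssim\|\nabla z(t_0)\|_2+\delta^{2/d}A_1+B_1$. Together with \eqref{dz}, this proves \eqref{H1}.

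For time translations, $\chi\lesssim\lambda^{-2}$ and $|\pa m|\lesssim\lambda^{-2}(n^2+m^2)$. Hence
$$\|z_t\|_{S^0}\lesssim C_0+A_2+B_2,\qquad\|z^{\rm in}_t\|_{S^0}\lesssim C_0+\delta^{2/d}A_2+B_2 .$$
Let $Z=\|z\|_{L^2_tL^{r_2}_x}$, which is finite. We have $|\mathcal N|\lesssim|\var|^p+m^2\jy^CQ$ and $\||z|^p\|_{2^*}\leq\|z\|_2^{4/d}\|z\|_{r_2}$. Therefore
$$\|\HH\|_{L^2_tL^{2^*}_x}\lesssim\delta^{4/d}Z+\delta A_2+B_2.$$
H\"older's inequality gives $\|V\var\|_{2^*}\lesssim n^{2/3}\|\var\|_{r_2}^{1/3}$. So $\|f'(W)z\|_{L^2_tL^{2^*}_x}\lesssim A_2^{2/3}Z^{1/3}$. Solving \eqref{zeq} for $\Delta z$ and using \eqref{scal}, we find $Z\lesssim C_0+A_2+B_2$. Finally $\Delta z^{\rm in}=-iz^{\rm in}_t-\HH$, so
$$A_2\lesssim C_0+\delta^{2/d}A_2+B_2.$$
This proves \eqref{H2}.
\end{proof}

\subsection{The stable regime}
Set
$$G(t)=\int_{t_0}^t\lambda^{-2}(n^2+m^2)\,ds,\qquad\Gamma=1+E(u)^2+\|\nabla z(t_0)\|_2^2+\beta(t_0)^2+|q(t_0)|.$$
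Note that $\lambda^{-2}m^2\,ds=q^2\,dt$. Fix a small $\lambda_*>0$, depending on a bound for $|E(u)|$, so that $u$ stays concentrated as long as $\lambda\leq10\lambda_*$.

\begin{lemma}\label{lem:stable}
$(i)$ If $u$ is concentrated on $[t_0,t]$ and $t\leq t_0+2$, then
\begin{equation}\label{Gbound}
G(t)+\|\nabla z(t)\|_2^2+|\E(t)|\lesssim\Gamma+\delta\sup_{[t_0,t]}q_+ .
\end{equation}

$(ii)$ Let $K\geq\Gamma/\delta$. Assume that $u$ is concentrated on $[t_0,t_1]$ with $t_1\leq t_0+1$, that $q$ reaches $K$ for the first time at $t_1$, and that $\lambda(t_1)\leq\lambda_*$. Then $b(t_1)>0$, and $u$ blows up at a time $T\leq t_1+C\lambda(t_1)$. Moreover $q\to\infty$, and \eqref{stable} holds.
\end{lemma}

\begin{proof}
By \eqref{ode2}, $(bq_+)_s=q_+(m+b^2)+O(\delta\lambda^{-2}|a|)$ almost everywhere. So for $t'<t''$,
\begin{equation}\label{qplus}
\int_{t'}^{t''}q_+^2\,dt\leq\big[bq_+\big]_{t'}^{t''}+C\delta\big(G(t'')-G(t')\big).
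\end{equation}
Lemma \ref{lem:energy} gives $\int q_-^2\,dt\lesssim E(u)^2+\delta^2G$. By \eqref{H1},
$$G+\|\nabla z\|_2^2\lesssim\|\nabla z(t_0)\|_2^2+\int q^2\,dt.$$
These three bounds and \eqref{ode2} prove $(i)$.

For $(ii)$, let $K_j=2^{j-1}K$. Let $t_j$ be the first time at which $q=K_j$, and let $\lambda_j=\lambda(t_j)$. We argue by induction on $j\geq1$. As long as $q\leq2K_j$, part $(i)$ gives $G+|\E|\lesssim\delta K_j$. Thus $\beta^2\sim K_j$ when $K_j/2\leq q\leq2K_j$, and $b$ keeps its sign while $q$ stays in this range.

By \eqref{ode2}, the increments of $q$ equal $\int2bq\,ds+O(\delta K_j)$. Since $q$ has risen from $K_j/2$ to $K_j$, we get $b(t_j)>0$. Hence $q\geq K_j/2$ from time $t_j$ until $q$ reaches $2K_j$. During this period $\log m$ varies by at most $CG/K_j\lesssim\delta$, so $\lambda_j/2\leq\lambda\leq2\lambda_j$. Also
$$K_j\gtrsim\int bq\,ds=\int\lambda^{-1}\beta q\,dt\gtrsim\lambda_j^{-1}K_j^{3/2}(t-t_j).$$
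It follows that $t_{j+1}$ exists, and that
$$t_{j+1}-t_j\lesssim\lambda_jK_j^{-1/2},\qquad\lambda_{j+1}^2=\tfrac12\big(1+O(\delta)\big)\lambda_j^2 .$$
Summing these bounds, $u$ blows up at a time $T\leq t_1+C\lambda_1$, and $T-t\leq C(u)\lambda(t)^{2-C\delta}$. For small $\delta$ this implies \eqref{stable}.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:two}}\label{ss:end}
Constants may now depend on $u$. Let $u$ blow up at $T$. Choose $t_0>T-\frac12$ such that $u$ is concentrated and $\lambda<\lambda_*/2$ on $[t_0,T)$.

If $q$ is not bounded above, then Lemma \ref{lem:stable}$(ii)$ applies to $u$. It also applies to all solutions with nearby data in $H^1$. So $u_0$ is an interior point of $\mathcal L$.

Assume now that $q$ is bounded above. By \eqref{Gbound}, $G$, $\E$ and $\|\nabla z\|_2$ are bounded. Hence so are $q$, $\beta$ and $\nu$, and $\E$ has a limit $\E_*$. By Sobolev's inequality $n\lesssim\lambda\|\nabla z\|_2$, so $|a|\lesssim\lambda^2$ and
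$$\lambda_t=-\beta+O(\lambda).$$
Therefore $\lambda\lesssim T-t$ and $u_0\notin\mathcal L$. This proves the first two assertions.

Let moreover $u_0\in H^2$. Since $\lambda^{-4}m^4\,ds=q^4\lambda^2\,dt$, estimate \eqref{H2} gives
\begin{equation}\label{key}
\|z_t\|_{S^0}^2+\int_{t_0}^T\lambda^{-4}n^2\,ds<\infty .
\end{equation}
Write $\bar\lambda(t)=\max_{[t,T)}\lambda$. We have $m\to0$ and $m^2\,ds=|mq|\,dt$. So \eqref{abound} gives, for $t$ near $T$,
\begin{equation}\label{mtail}
\sup_{[t,T)}|m|\lesssim\bar\lambda^4+(T-t)\sup_{[t,T)}|m|,\qquad\text{hence}\qquad\sup_{[t,T)}|m|\lesssim\bar\lambda(t)^4 .
\end{equation}

We claim that $\E_*>0$. Suppose not. Take $t$ close to $T$ with $\lambda(t)=\bar\lambda(t)$, and let $g=G(T)-G(t)$. On $[t,T)$ we have $q_-\leq\E_+\lesssim g$. By \eqref{key}, \eqref{qplus} and \eqref{mtail},
$$g\lesssim\bar\lambda^2+\int_t^Tq^2\,dt',\qquad\int_t^Tq^2\,dt'\leq C\bar\lambda^2+C(T-t)g^2+C_d\,\delta g .$$
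In the first bound the integral has coefficient one, so $g\lesssim\bar\lambda^2$. As long as $\lambda\geq\bar\lambda(t)/2$, we then have $\beta^2=\E+q\lesssim\bar\lambda(t)^2$, and so $|\lambda_t|\lesssim\bar\lambda(t)$. Thus $\lambda$ cannot reach $\bar\lambda(t)/2$ before time $T$. This is absurd, and the claim follows.

Write $\E_*=\ell^2$ with $\ell>0$, and $\theta=T-t$. By \eqref{ode2}, $b_t=-\E+O(\lambda^{-2}|a|)$, and $\int_t^T|a|\,ds\lesssim\theta^2$. So $b=\ell^2\theta+o(\theta)$. Then $(\lambda^2)_t=-2b+O(\lambda^2)$ gives $\lambda=\ell\theta+o(\theta)$. By \eqref{key} and \eqref{mtail}, $m=O(\theta^4)$ and $\int\lambda^{-4}|a|\,ds<\infty$. Integrating \eqref{ode} and \eqref{ode2}, we obtain
\begin{gather*}
\beta=\ell+O(\theta^2),\qquad\lambda=\ell\theta+O(\theta^3),\qquad\nu=\nu_*+O(\theta^3),\\
x_0=x_*-2\nu_*\theta+O(\theta^4),\qquad\gamma=\gamma_*+\frac1{\ell^2\theta}-|\nu_*|^2\theta+O(\theta).
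\end{gather*}
The leading terms solve \eqref{ode} with $m=0$ and $a=0$. They are the parameters of an image $S_*$ of $S$. Hence $\|\G(Q+m\rho)-S_*\|_2\lesssim\theta$. By \eqref{key}, $z$ is Lipschitz in time with values in $L^2$, and it is bounded in $H^1$. So $\|z-u^*\|_2\lesssim\theta$ for some $u^*\in H^1$. This proves \eqref{BWform}. \qed

\section{Proof of Theorem \ref{thm:manifold}}

\subsection{Three possible outcomes}
Let $u$, $T$, $t_0$ and $\ell$ be as in Section \ref{ss:end}. Fix $K$ such that $K>2\Gamma/\delta$ and $q<K/2$ for $u$. Consider a solution $v$ with data close to $u_0$ in $H^2$. From now on the parameters are those of $v$. As long as $t\leq t_0+1$, $\lambda\leq\lambda_*$ and $q\leq K$, the arguments of Section \ref{ss:end} give
\begin{equation}\label{unif}
|q|+|\beta|+|\nu|\leq C,\qquad|\lambda_t+\beta|\leq C\lambda,\qquad\int_{t_0}^t\lambda^{-4}n^2\,ds\leq C .
\end{equation}
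Here and below, $C$ is independent of $v$ and of the small number $\tau$.

Set $t_1=T-\tau$. Choose an open neighborhood $\V\subset\mathcal B$ of $u_0$ in $H^2$ such that, for $v_0\in\V$, the conditions above hold on $[t_0,t_1]$ with $q<K$, and
$$\lambda(t_1)=\ell\tau+o(\tau),\qquad\beta(t_1)=\ell+o(1),\qquad|m(t_1)|\leq C\lambda(t_1)^4 .$$
The symbol $o$ refers to the limit $\tau\to0$. We follow $v$ on the window $[t_1,T+\tau]$, as long as it exists and $q\leq K$. By \eqref{unif}, \eqref{abound} and \eqref{ode2},
\begin{equation}\label{window}
\lambda\leq C\tau,\qquad\E=\ell^2+o(1),\qquad b=\ell^2(T-t)+o(\tau).
\end{equation}
As in \eqref{mtail}, for $t<t'$ in the window,
\begin{equation}\label{drift}
|m(t')-m(t)|\leq C\max_{[t,t']}\lambda^4+C\tau\min\big(|m(t)|,|m(t')|\big).
\end{equation}
In particular $|m|\leq C\tau^4$. We divide $\V$ into three sets.

$\bullet$ $v_0\in\V_+$ if $q$ reaches $K$ in the window. At that time $\lambda\leq C\tau^2$, and $b>0$ by Lemma \ref{lem:stable}. By \eqref{window} and the same lemma, $v_0\in\mathcal L$ and $v$ blows up before time $T+o(\tau)$.

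$\bullet$ $v_0\in\M$ if $v$ blows up in the window with $q<K$. Then $b\to0$, so the blowup time is $T_v=T+o(\tau)$. By Section \ref{ss:end}, $v$ satisfies \eqref{BWform}.

$\bullet$ $v_0\in\V_-$ if $v$ exists on the whole window with $q<K$.

The set $\V_-$ is open by continuity of the flow. So is $\V_+$, since $q$ goes on to exceed $K$ inside the window. We call $[t_1,t]$ \emph{collapsing} if $|q|\leq\ell^2/2$ on it. Since $\beta^2=\E+q$, on such an interval $\ell/2\leq-\lambda_t\leq2\ell$.

\begin{lemma}\label{lem:exit}
There is $C_1$ with the following property. If $[t_1,t]$ is collapsing, $|q(t)|\leq\ell^2/8$ and $\pm m(t)\geq C_1\lambda(t)^4$, then $v_0\in\V_\pm$. Moreover, if $v_0\in\M$, then $|m|\leq C_1\lambda^4$ on $[t_1,T_v)$.
\end{lemma}

\begin{proof}
By \eqref{drift}, $m/m(t)\in[\frac12,2]$ after time $t$, as long as $\lambda\leq2\lambda(t)$. Since $q$ is bounded, $\lambda$ is bounded below during this period.

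If $m(t)>0$, then $\beta^2>\E$. So $b$ stays positive and $\lambda$ decreases. By \eqref{window} this cannot last until $T+\tau$. Hence $q$ reaches $K$.

If $m(t)<0$, then $q<0$ during this period. Either the period lasts until $T+\tau$, and $v_0\in\V_-$, or $\lambda$ reaches $2\lambda(t)$. At that moment $|q|\leq\ell^2/16$ and $\lambda_t\geq0$, so $\beta<-\ell/2$. From then on, $\lambda$ increases as long as $|q|\leq\ell^2/2$. But while $\lambda$ increases, \eqref{drift} gives $|q|\leq\ell^2/4$. So this continues until $T+\tau$, and $v_0\in\V_-$.

For the last claim, take $C_1$ so large that $|m(t_1)|<C_1\lambda(t_1)^4$. Then apply the first claim at the first time of equality.
\end{proof}

\subsection{The linearized flow}
Let $v_0\in\V$ and $\phi\in H^2$. Let $\pa$ be the derivative along the solutions with data $v_0+\epsilon\phi$, and let $\zeta=\pa z$. Define
$$D=|\pa m|+\lambda^2(|\pa\beta|+|\pa\nu|)+\lambda(|\pa\lambda|+|\pa x_0|)+\lambda^3|\pa\gamma|+\lambda\|\zeta\|_2 .$$

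\begin{lemma}\label{lem:flow}
Let $\eta$ and $\tau$ be small. Assume that $[t_1,t_3]$ is collapsing and $|q(t_3)|\leq\eta$. Then, for $t_1\leq t_2\leq t\leq t_3$,
$$D(t)\leq CD(t_2),\qquad|\pa m(t)-\pa m(t_2)|\leq C\big(\eta^2+\lambda(t_2)^{1/2}\big)D(t_2).$$
\end{lemma}

\begin{proof}
Write $\lambda_j=\lambda(t_j)$. Let $\bar D$ be the supremum over $[t_2,t_3]$ of $D-\lambda\|\zeta\|_2$. Then $\chi\lesssim\bar D\lambda^{-3}$. By \eqref{drift}, $|m|\lesssim\eta\lambda_3^2+\lambda^4$. Together with \eqref{unif} and $dt\sim|d\lambda|$, this gives
\begin{equation}\label{spare}
|q|\lesssim\eta+\tau^2,\qquad\int_{t_2}^{t_3}\lambda^{-3}(n^2+m^2)\,ds\lesssim\eta^2+\lambda_2 .
\end{equation}
By \eqref{dz} and \eqref{unif},
\begin{equation}\label{zetagrowth}
\|\zeta\|_{S^0([t_2,t])}\lesssim\lambda(t)^{-1}\big(D(t_2)+\bar D\big).
\end{equation}

Put $e=|\pa a|+\chi|a|$ and $I=\int_{t_2}^{t_3}e\,ds$. Consider a dyadic piece of $[t_2,t_3]$ on which $\lambda\sim\sigma$. Its length in $s$ is $O(1/\sigma)$. On this piece,
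$$\big\|n+|m|\big\|_{L^2_s}\lesssim\sigma^{3/2},\qquad\big\|[\zeta]+|\pa m|\big\|_{L^2_s}\lesssim\sigma^{-1}\big(D(t_2)+\bar D\big).$$
We sum over $\sigma\lesssim\lambda_2$ and use \eqref{da} and \eqref{spare}. The result is
\begin{equation}\label{Ibound}
I\lesssim\big(\eta^2+\lambda_2^{1/2}\big)\big(D(t_2)+\bar D\big).
\end{equation}

Differentiating \eqref{ode} gives
\begin{align*}
|(\pa m)_t|&\lesssim\lambda^{-2}e,\\
|(\pa\beta)_t|+|(\pa\nu)_t|&\lesssim\lambda^{-3}\big(|\pa m|+|q|\lambda|\pa\lambda|+e\big),\\
|(\pa\lambda)_t|+|(\pa x_0)_t|&\lesssim|\pa\beta|+|\pa\nu|+\lambda^{-1}e,\\
|(\pa\gamma)_t|&\lesssim\lambda^{-3}|\pa\lambda|+|\pa\nu|+\lambda^{-2}e .
\end{align*}
We integrate these inequalities in the order given, using $\int_{t_2}^t\lambda^{-j}dt'\lesssim\lambda(t)^{1-j}$ for $j\geq2$. We obtain
$$|\pa m(t)-\pa m(t_2)|\lesssim I,\qquad\bar D\lesssim D(t_2)+I+(\eta+\tau^2)\bar D.$$
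By \eqref{Ibound}, $\bar D\lesssim D(t_2)$. The lemma now follows from \eqref{zetagrowth} and \eqref{Ibound}.
\end{proof}

Let $v_0\in\M$. By Lemma \ref{lem:exit}, $|q|\lesssim\lambda^2$ on $[t_1,T_v)$. So Lemma \ref{lem:flow} shows that $D(t)\leq CD(t_1)$, and that the limit
$$\mathfrak l_v(\phi)=\lim_{t\to T_v}\pa m(t)$$
exists, with
\begin{equation}\label{ell}
|\mathfrak l_v(\phi)-\pa m(t)|\leq C\lambda(t)^{1/2}D(t)\qquad(t_1\leq t<T_v).
\end{equation}
We now fix $\tau$ small. Then $D(t_1)\leq C'\|\phi\|_2$, where $C'$ denotes constants which may depend on $\tau$. Thus $\mathfrak l_v$ is a linear form which is bounded for the $L^2$ norm.

This form is not zero. The variation $\pa u(t_1)=\G\rho$ changes only the parameter $m$, so it has $\pa m(t_1)=D(t_1)=1$. The linearized flow is invertible on $L^2$, so this variation can be approximated using data $\phi_0\in H^2$. By \eqref{ell} and continuity at time $t_1$,
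\begin{equation}\label{transv}
\mathfrak l_v(\phi_0)\geq\tfrac12\qquad\text{for all }v_0\in\M\text{ close to }u_0 .
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:manifold}}

\begin{lemma}\label{lem:cross}
Let $\bar v_0\in\M$ and $\sigma>0$. There is a convex neighborhood $\V'\subset\V$ of $\bar v_0$ with the following property. Let $v_0\in\M\cap\V'$, and let $\phi\in H^2$ satisfy $\|\phi\|_2=1$ and $\mathfrak l_{\bar v}(\phi)\geq\sigma$. Then $v_0\pm\epsilon\phi\in\V_\pm$ for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
Choose $\eta$ small in terms of $\sigma$, then $t_2$ close to $T_{\bar v}$, and then $\V'$ small. By \eqref{ell} and continuity, we can arrange the following for all data in $\V'$ and all such $\phi$. The interval $[t_1,t_2]$ is collapsing, and
$$|q(t_2)|\leq\eta/2,\qquad D(t_2)\leq C',\qquad|\pa m(t_2)-\mathfrak l_{\bar v}(\phi)|\leq\sigma/4.$$
Here $C'$ is independent of $\eta$ and $t_2$. By Lemma \ref{lem:flow}, as long as $|q|\leq\eta$ after time $t_2$,
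\begin{equation}\label{mono}
\sigma/2\leq\pa m\leq C',\qquad|\pa(\lambda^2)|\leq C'.
\end{equation}

Let $\lambda^0$ be the scale of $v$. For a small constant $c>0$, define $t_\epsilon\in(t_2,T_v)$ by $c\,\lambda^0(t_\epsilon)^2=\epsilon$. Consider all the data $v_0+\epsilon'\phi$ with $|\epsilon'|\leq\epsilon$. As long as $t\leq t_\epsilon$ and all these solutions exist with $|q|\leq\eta$, we may integrate \eqref{mono} in $\epsilon'$. With Lemma \ref{lem:exit}, this gives
$$\big|\lambda^2-(\lambda^0)^2\big|\leq C'c\,(\lambda^0)^2,\qquad|m|\leq C_1(\lambda^0)^4+C'c\,(\lambda^0)^2 .$$
If $c$ and $\lambda^0(t_2)$ are small in terms of $\eta$, these bounds imply $\lambda\sim\lambda^0$ and $|q|\leq3\eta/4$. By continuity they hold up to time $t_\epsilon$. At that time, for $\epsilon'=\pm\epsilon$,
$$\pm m\geq\tfrac12\sigma\epsilon-C_1(\epsilon/c)^2\geq C_1\lambda^4$$
if $\epsilon$ is small. Lemma \ref{lem:exit} completes the proof.
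\end{proof}

Consider a compact segment in $\V'$ whose direction is as in Lemma \ref{lem:cross}. Its intersection with $\M$ is closed and discrete, hence finite. Between two consecutive points of $\M$, the segment would start in $\V_+$ and end in $\V_-$ without meeting $\M$. This is impossible, since $\V_\pm$ are open and disjoint. So the segment meets $\M$ at most once. In other words,
\begin{equation}\label{strict}
|\mathfrak l_{\bar v}(v_0-v_0')|\leq\sigma\|v_0-v_0'\|_2\qquad\text{for all }v_0,v_0'\in\M\cap\V'.
\end{equation}

Take first $\bar v_0=u_0$ and $\sigma$ small, and let $Y\subset H^2$ be the kernel of $\mathfrak l_u$. By \eqref{transv} and Lemma \ref{lem:cross}, $u_0\pm\epsilon_0\phi_0\in\V_\pm$ for some small $\epsilon_0>0$. Since $\V_\pm$ are open, $u_0+y\pm\epsilon_0\phi_0\in\V_\pm$ for all $y$ in a small ball $B_Y$ of $Y$. So for each $y\in B_Y$ there is exactly one $g(y)\in(-\epsilon_0,\epsilon_0)$ with $u_0+y+g(y)\phi_0\in\M$. Moreover, for $|\epsilon|\leq\epsilon_0$,
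$$u_0+y+\epsilon\phi_0\in\V_\pm\qquad\text{when}\qquad\pm(\epsilon-g(y))>0 .$$
By \eqref{strict}, the function $g$ is Lipschitz.

Now apply \eqref{strict} at an arbitrary point $\bar v_0=u_0+\bar y+g(\bar y)\phi_0$ of the graph, with $\sigma$ arbitrarily small. By \eqref{transv},
$$g(y)-g(y')=-\frac{\mathfrak l_{\bar v}(y-y')}{\mathfrak l_{\bar v}(\phi_0)}+o\big(\|y-y'\|_{H^2}\big)\qquad\text{as }y,y'\to\bar y .$$
Thus $g$ is strictly differentiable at every point of $B_Y$, and so it is of class $C^1$. The theorem follows with
$$\mathcal U=\{u_0+y+\epsilon\phi_0:y\in B_Y,\ |\epsilon|<\epsilon_0\},\qquad\mathcal U_\pm=\mathcal U\cap\V_\pm,$$
and with $\M$ replaced by $\M\cap\mathcal U$. \qed

\end{document}
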